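# The $C^r$ closing lemma with any number of one-dimensional center bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $C^r$ closing lemma, for every $r\le\infty$, at each nonwandering point whose chain class is partially hyperbolic with a center that has a dominated splitting into line bundles. The center may have any dimension, and no orientability or integrability is assumed. It follows that the $C^r$ closing lemma holds on a $C^1$-open and dense subset of the diffeomorphisms away from homoclinic tangencies. We also prove a volume-preserving version and, when the center lines have invariant orientations, a chain closing and connecting lemma with a linear bound on the perturbation.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d$, with volume $m$. Let $f\in\mathrm{Diff}^r(M)$, where $r\in\{1,2,\dots,\infty\}$. A point is *$C^r$-closable* if it is periodic for diffeomorphisms arbitrarily $C^r$-close to $f$.

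A point $x'$ is *chain attainable* from $x$ if, for every $\delta>0$, some $\delta$-pseudo-orbit $x_0,\dots,x_n$ with $n\ge1$ goes from $x$ to $x'$. Mutual attainability divides the chain recurrent set $CR(f)\supset\Omega(f)$ into compact invariant *chain classes*.

### Previous results

For $r=1$, the closing lemma is due to Pugh [P], its conservative version to Pugh and Robinson [PR], and the connecting lemma for pseudo-orbits to Bonatti and Crovisier [BC]. For $r\ge2$ there are results for area-preserving surface maps [AI, CPZ, EH] and for certain symplectic maps near products [XZ]. For general partially hyperbolic diffeomorphisms, the best results I know are the following.

* Gan and Shi [GS] proved the $C^r$ closing lemma, in both the general and the volume-preserving setting, when there is a global splitting $TM=E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$.
* Shi and Wang [SW] proved chain closing and orbit connecting lemmas when, in addition, $f$ is dynamically coherent and preserves an orientation of $E^c$. Their generic consequences also assume plaque expansivity.

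### New results

**Definition.** A compact invariant set $\Lambda$ has *simple center* if there is a continuous invariant splitting
$$T_\Lambda M=E_0\oplus E_1\oplus\dots\oplus E_k\oplus E_{k+1},\qquad \dim E_1=\dots=\dim E_k=1,$$
and constants $C>0$, $\lambda\in(0,1)$, such that at each point of $\Lambda$, for $n\ge0$ and $a<b$,
$$\|Df^n|E_0\|,\quad \|(Df^n|E_{k+1})^{-1}\|,\quad \|Df^n|E_a\|\,\|(Df^n|E_b)^{-1}\|\ \le\ C\lambda^n. \tag{1}$$
The number $k\ge0$ is arbitrary, and $E_0=E^s$ and $E_{k+1}=E^u$ may be zero. The center is *oriented* if each of $E_1,\dots,E_k$ has a continuous $Df$-invariant orientation.

**Theorem A.** *Let $x\in\Omega(f)$, and suppose that the chain class of $x$ has simple center. Then $x$ is $C^r$-closable. For any neighborhood $U_0$ of $x$, the perturbation can be taken equal to $f$ outside $U_0\cup f^{-1}(U_0)$.*

**Theorem B.** *Suppose that $f$ preserves $m$ and that $M$ has simple center. Then every point is $C^r$-closable within $\mathrm{Diff}^r_m(M)$.*

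**Theorem C.** *Let $\Lambda$ be either $M$ or a chain class, and suppose it has oriented simple center. There are smooth vector fields $X_1,\dots,X_k$ and constants $K,\delta_0>0$ with the following property. For $\tau\in\mathbb R^k$, let $f_\tau$ be $f$ followed by the time-one map of $\sum\tau_lX_l$. If $\delta\le\delta_0$ and $x_0,\dots,x_n$ is a $\delta$-pseudo-orbit with $x_0,x_n\in\Lambda$, then there are $\tau$ and $y$ with*
$$|\tau|+\operatorname{dist}(y,x_0)+\operatorname{dist}(f_\tau^ny,x_n)\le K\delta .$$
*If $x_n=x_0$, one can also require $f_\tau^ny=y$.*

In the setting of Theorem C, conjugating by a diffeomorphism near the identity shows that every chain recurrent point of $\Lambda$ is $C^r$-closable. Likewise, if $x,x'\in\Lambda$ and $x'$ is chain attainable from $x$, an arbitrarily $C^r$-small perturbation puts $x'$ on the forward orbit of $x$.

Let $\overline{HT}$ be the $C^1$-closure of the set of diffeomorphisms with a homoclinic tangency.

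**Corollary D.**

1. *There is a $C^1$-open and $C^1$-dense subset $\mathcal P$ of $\mathrm{Diff}^1(M)\setminus\overline{HT}$ such that, for every $r$, every nonwandering point of every $f\in\mathcal P\cap\mathrm{Diff}^r(M)$ is $C^r$-closable. A $C^r$-generic such $f$ satisfies $\Omega(f)=\overline{\mathrm{Per}(f)}$.*
2. *For $d\ge2$, periodic points are dense for $C^r$-generic volume-preserving $f$ for which $M$ has simple center.*
3. *For $C^r$-generic $f$ for which $M$ has oriented simple center, $CR(f)=\overline{\mathrm{Per}(f)}$, and chain transitivity implies transitivity.*

The main theorems of [GS] are the case of Theorems A and B with a global splitting and $k=1$. Theorem C and Corollary D(3) are new even for $k=1$, since they remove dynamical coherence and plaque expansivity from [SW]. I do not know whether chain closing holds without the orientation hypothesis.

For an example, take a diffeomorphism $h$ of $\mathbb T^2$ with a dominated splitting, a sink and a source, obtained by two derived-from-Anosov deformations. Take its product with a sufficiently strong Anosov automorphism. Theorem A applies to every nearby map. None of these maps is partially hyperbolic with one-dimensional center, because each has periodic points whose stable dimensions differ by two.

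### Method

Pushing by a vector field with positive center component is the idea of [GS]. We replace their periodic center curves by a penalized minimization, in the spirit of Ekeland's principle [E]. If the gap of an almost closed orbit has a positive minimum, the first-order conditions give an invariant covector along the orbit. Domination forces this covector to be dual to a single center line. A push along that line then decreases the gap, provided that intermediate returns do not reverse the line. Section 3 introduces an index of returns that rules out such reversals.

## 2. Cocycles near $\Lambda$

Let $\Lambda$ be $M$ or a chain class, with simple center. We use two standard facts.

**Localization.** A pseudo-orbit with small enough jumps, and with both ends close enough to $\Lambda$, stays in any prescribed neighborhood of $\Lambda$. Otherwise, passing to a limit gives a point outside the chain class that is attainable from it and from which it is attainable.

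Extend the bundles $E_a$ continuously to a neighborhood of $\Lambda$. A *$\delta$-cocycle* is a sequence of linear maps $L_i:T_{y_i}M\to T_{y_{i+1}}M$, $i\in\mathbb Z$, each $\delta$-close to $Df(z)$ for some $z\in\Lambda$. Closeness includes both base points.

**Lemma 1.** *Given $\eta>0$, if $\delta$ is small enough, every $\delta$-cocycle has an invariant splitting $T_{y_i}M=\bigoplus_aF_a(i)$ with $F_a(i)$ within angle $\eta$ of $E_a(y_i)$. It satisfies (1), with constants independent of the cocycle. It is the unique dominated splitting with these dimensions, so it is periodic if the cocycle is.*

This is the usual robustness of dominated splittings [BDV, Appendix B]. The estimates (1) are equivalent to strict invariance, contraction and expansion conditions on cone fields under a fixed iterate. These conditions are open and involve boundedly many consecutive maps, so they hold for $\delta$-cocycles.

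For $1\le j\le k$, the map $L_i$ sends $E_j(y_i)$ close to $E_j(y_{i+1})$, and therefore transports orientations. This transport depends only on $L_i$. It agrees with the transport along the nearby invariant lines $F_j$.

## 3. The index of a return

Sections 3 and 4 serve for both Theorem A and Theorem B.

* For Theorem A, let $\Lambda$ be the chain class of $x$. Let $\mathcal D$ consist of the $g\in\mathrm{Diff}^r(M)$ such that $g\circ f^{-1}$ is the identity outside $U_0$.
* For Theorem B, let $\Lambda=M$, let $\mathcal D=\mathrm{Diff}^r_m(M)$, and let $x$ be any point.

It suffices to find $g_\nu\to f$ in $\mathcal D$ with periodic points $p_\nu\to x$. Indeed, choose diffeomorphisms $h_\nu\to\mathrm{id}$ in $C^\infty$ with $h_\nu(p_\nu)=x$, supported in $U_0$ in the first case and volume-preserving in the second. Then $h_\nu g_\nu h_\nu^{-1}$ are the required perturbations.

We therefore assume the following, and seek a contradiction.

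> **(H)** There are neighborhoods $\mathcal U$ of $f$ in $\mathcal D$ and $U$ of $x$ such that no $g\in\mathcal U$ has a periodic point in $U$.

### Returns

Choose a chart centered at $x$ in which the spaces $V_a=E_a(x)$ are coordinate subspaces, with $V_j=\mathbb Re_j$ for $1\le j\le k$. The remaining coordinates are called stable or unstable. Superscripts denote coordinates, and norms in the chart are Euclidean.

Fix $\eta>0$, sufficiently small in terms of $d$. The constants in $O(\eta)$ depend only on $d$.

A *return* is a triple $R=(g,y,n)$ with $g\in\mathcal U$ and $n\ge1$, whose *ends* $y$ and $g^ny$ lie in $U$. Put $y_i=g^iy$. The *gap* of $R$ is
$$D(R)=y_n-y_0,$$
which is nonzero by (H). Regard a matrix $J$ near $I$ as a map $T_{y_n}M\to T_{y_0}M$. The *$J$-closed cocycle* of $R$ is the periodic repetition of
$$Dg(y_0),\ \dots,\ Dg(y_{n-2}),\ J\,Dg(y_{n-1}).$$

Shrink $U$ and $\mathcal U$. By localization, Lemma 1 then applies to these cocycles for all returns and all $J$ in a fixed neighborhood of $I$. We may assume that $E_a$ is $\eta$-close to $V_a$ on $U$, and that $F_a(i)$ is $\eta$-close to $V_a$ whenever $y_i\in U$.

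Since $x$ is not periodic, further shrinking makes all return times as large as we wish. Taking $J=I$, we obtain for every return
$$Dg^n(y)=P\operatorname{diag}(A_s,\mu_1,\dots,\mu_k,A_u)P^{-1},\qquad P=I+O(\eta), \tag{2}$$
where
$$\|A_s\|\le\eta,\qquad\|A_u^{-1}\|\le\eta,\qquad|\mu_j/\mu_l|\le\eta\quad(j<l).$$
The $\mu_j$ are simple eigenvalues. For fixed $n$, they and their eigenlines depend continuously on $(g,y)$.

Let $\sigma_j(R)$ be the sign of $\mu_j$. It records the transport of the orientation of $E_j$ along the orbit segment. In particular, it is multiplicative when a return is cut at an intermediate visit to $U$.

Finally, shrink $U$ to a ball centered at $x$, and rescale the chart so that its radius is $10d$. This does not affect (2). Let $B$ be the concentric open ball of radius $1/20$.

### The graph of a return

Let $R=(g,y,n)$ have both ends in $B$. Let $G$ be the component containing $(y_0,y_n)$ of the graph of $g^n$ in $U\times U$. It is a closed submanifold of $U\times U$. Its points are returns, and the signs $\sigma_j$ are constant on it. Set
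$$S=\operatorname{diag}(I,\sigma_1,\dots,\sigma_k,I),\qquad s(z,z')=(z-y_0)+S(z'-y_n).$$

On $G$, put $\alpha_j=(1+|\mu_j|)^{-1}$. By (2), the tangent vectors to $G$ are
$$\Big(P\operatorname{diag}\big(I,(\alpha_j)_j,A_u^{-1}\big)w,\ \ P\operatorname{diag}\big(A_s,(\sigma_j(1-\alpha_j))_j,I\big)w\Big),\qquad w\in\mathbb R^d.$$
The derivative of $s$ sends this vector to $(I+O(\eta))w$. Thus $s|G$ is a local diffeomorphism, and both components of any local inverse have derivative of norm at most $2$.

Consequently every radial segment in $[-4,4]^d$ lifts to $G$, starting at $(y_0,y_n)$. Indeed, along the lift each end moves by at most $8\sqrt d$, and so stays in a compact subset of $U$. These lifts define a $C^1$ inverse branch $(z(s),z'(s))$ on $[-4,4]^d$, which we call the *patch* of $R$. For fixed $n$ it depends continuously on $(g,y)$. By uniqueness of lifts, a path in $G$ starting at $R$ stays in the patch as long as its image under $s$ stays in $[-4,4]^d$.

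For a scale $0<\rho\le4$ and $u\in Q=[-1,1]^d$, write
$$p(u)=\frac{z(\rho u)-y_0}{\rho},\qquad q(u)=\frac{S(z'(\rho u)-y_n)}{\rho}=u-p(u).$$
Regard $\alpha_j$ as a function of $u$. Then
$$Dp=\operatorname{diag}(I,\alpha_1,\dots,\alpha_k,0)+O(\eta). \tag{3}$$
For $1\le j\le k$, integrating first along the $j$th axis gives
$$p^j(u)=\int_0^{u^j}\alpha_j(te_j)\,dt+O(\eta). \tag{4}$$
Define
$$a_j=a_j(R,\rho)=\frac12\int_{-1}^1\alpha_j(te_j)\,dt\in[0,1].$$
By (4), on $Q$ we have
$$|p^j|\le2a_j+O(\eta),\qquad|q^j|\le2(1-a_j)+O(\eta). \tag{5}$$
So $a_j$ near $1$ means that direction $j$ is contracted at scale $\rho$, and $a_j$ near $0$ means that it is expanded. Call $j$ *neutral* at scale $\rho$ if $1/10\le a_j\le9/10$.

**Lemma 2.** *Let $R=(g,y,n)$ have both ends in $B$.*

(a) *At each scale $\rho\in[10|D(R)|,4]$ there is exactly one neutral $j$. It satisfies $\sigma_j(R)=+1$, and $a_l=O(\eta)$ for $l>j$.*

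(b) *This $j$ is independent of $\rho$, and is locally constant in $(g,y)$. We call it the **index** $j(R)$.*

(c) *Suppose the ball of radius $30d|D(R)|$ about $y$ lies in $B$. Then there is a return $\bar R=(g,\bar y,n)$ of the same index $j$, with both ends in that ball, such that*
$$D(\bar R)=\big(D(R)^j+O(\eta)|D(R)|\big)e_j.$$

*Proof.* (a) For $j<l$, apply Green's formula to $q^j\,dp^l$ on the square $Q\cap\operatorname{span}(e_j,e_l)$. By (3), the area integrand is $(1-\alpha_j)\alpha_l+O(\eta)$. This is $O(\eta)$, because $(1-\alpha_j)\alpha_l\le|\mu_j/\mu_l|$.

On the boundary, the sides $u^l=\pm1$ contribute $O(\eta)$. On each side $u^j=\pm1$, we have $q^j=q^j(\pm e_j)+O(\eta)$, and $p^l$ changes by $2a_l+O(\eta)$ as $u^l$ runs from $-1$ to $1$. Since $q^j(e_j)-q^j(-e_j)=2(1-a_j)+O(\eta)$, we conclude that
$$(1-a_j)a_l=O(\eta)\qquad(j<l). \tag{6}$$
Hence, if $j$ is neutral, then $a_l=O(\eta)$ for $l>j$ and $a_l=1-O(\eta)$ for $l<j$. In particular, there is at most one neutral direction.

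The gap of the return with parameter $u$, divided by $\rho$, is
$$\Delta(u)=D(R)/\rho+Sq(u)-p(u),\qquad|D(R)/\rho|\le1/10.$$
The $i$th coordinate of $Sq-p$ equals:

* $-u^i+O(\eta)$ if $i$ is stable;
* $u^i+O(\eta)$ if $i$ is unstable;
* $-u^i$ if $i$ is central and $\sigma_i=-1$;
* $u^i-2p^i=-u^i+2q^i$ if $i$ is central and $\sigma_i=+1$.

In the last case, if $i$ is not neutral, (5) bounds one of $|2p^i|$, $|2q^i|$ by $2/5+O(\eta)$ throughout $Q$.

Therefore $\Delta^i$ has constant and opposite signs on the two faces $u^i=\pm1$, unless $i$ is neutral with $\sigma_i=+1$. If there were no such $i$, the Poincaré–Miranda theorem would give a zero of $\Delta$, contrary to (H). This proves (a).

(b) The $a_l$ are continuous in $(g,y,\rho)$. So each non-neutral direction remains non-neutral under small changes, and (b) follows from (a).

(c) Take $\rho=10|D(R)|$. All returns with parameter in $Q$ have their ends in the stated ball, and have index $j$ by (b). Apply Poincaré–Miranda to $(\Delta^i)_{i\ne j}$ on the slice $u^j=0$. This gives a point where all these coordinates vanish. On that slice, $p^j$ and $q^j$ are $O(\eta)$ by (4), which gives the remaining coordinate. ∎

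**Lemma 3.** *Let $R=(g,y,n)$ and $0<i<n$, with $y_0,y_i,y_n\in B$. Put $R'=(g,y,i)$ and $R''=(g,y_i,n-i)$. Then*
$$j(R)\le\max\{j(R'),j(R'')\}.$$
*Consequently, if $R$ has index $j$ and both $R'$ and $R''$ have index at most $j$, then $\sigma_j(R')=+1$.*

*Proof.* Suppose $j=j(R)$ exceeds both other indices.

On the patch of $R$, the $j$th eigenline in (2) defines a continuous line field. In the coordinate $s$ it is $O(\eta)$-close to $\mathbb Re_j$. Peano's theorem gives an integral curve through $0$ of the form $s(t)=te_j+O(\eta)$, with $s^j(t)=t$, for $t\in[-1,1]$.

Let $z(t)$ and $z'(t)$ be the ends of the corresponding return. Each stays within distance $3$ of its position at $t=0$. Put $w(t)=g^iz(t)$.

Consider the maximal interval about $0$ on which $|w(t)-w(0)|\le1$. On this interval, $(z(t),w(t))$ lies in the patch of $R'$ and $(w(t),z'(t))$ lies in the patch of $R''$, because their $s$-coordinates have norm at most $4$. By Lemma 2(a), both $a_j(R',4)$ and $a_j(R'',4)$ are $O(\eta)$. So (5) gives
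$$z^j(t)-z^j(0)=O(\eta),\qquad w^j(t)-w^j(0)=O(\eta). \tag{7}$$

The velocity $\dot w(t)$ is nonzero and belongs to the line $F_j(i)$ of the $I$-closed cocycle of $(g,z(t),n)$. This line is $\eta$-close to $\mathbb Re_j$. Hence $w^j$ is monotone and
$$|w(t)-w(0)|\le2|w^j(t)-w^j(0)|=O(\eta).$$
The maximal interval is therefore all of $[-1,1]$. But (4) gives
$$z^j(1)-z^j(-1)=2a_j(R,1)+O(\eta)\ge1/5-O(\eta),$$
contradicting (7).

For the last assertion, one of $R',R''$ has index exactly $j$, and hence has $\sigma_j=+1$. Since $\sigma_j(R')\sigma_j(R'')=\sigma_j(R)=+1$, both signs are positive. ∎

## 4. Minimizing the gap

**Lemma 4.** *Let $R_\nu$ be returns of index $j$ for maps $g_\nu\to f$ in $\mathcal D$, with both ends tending to a point $x_*\in B$. Let $B'$ be an open ball about $x_*$ with closure in $B$. Let $Z$ be a smooth vector field whose flow satisfies $\varphi_\tau\circ\mathcal D\subset\mathcal D$.*

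*Then for every small $\varepsilon>0$ there are $\nu\ge1/\varepsilon$, $|\tau|\le\varepsilon$, and a return $R=(g,y,n)$ of index $j$ with*
$$g=\varphi_\tau\circ g_\nu,\qquad y\in B',\qquad|D(R)|\le\varepsilon.$$
*Moreover, there are a matrix $J$ with $\|J-I\|\le\varepsilon$ and covectors $\xi_i\in T^*_{y_i}M$, $0\le i\le n$, such that:*

(i) *$\xi_i=\xi_{i+1}Dg(y_i)$ for $i<n$, $\ \xi_n=\xi_0J$, $\ |\xi_n|=1$, and $|\xi_n(e_j)|\ge1/2$;*

(ii) *$\ker\xi_i=\bigoplus_{a\ne j}F_a(i)$ for $i<n$, where the splitting is that of the $J$-closed cocycle;*

(iii) *$\big|\sum_{i=1}^n\xi_i(Z(y_i))\big|\le\varepsilon$.*

*Proof.* Choose a smooth function $0\le\beta\le1$ with $\{\beta>0\}=B'$. Choose $\tau_0>0$ such that $\varphi_\tau g_\nu\in\mathcal U$ for $|\tau|\le\tau_0$ and large $\nu$.

Fix a large $\nu$, write $R_\nu=(g_\nu,\hat y,n)$, and put $\kappa=|D(R_\nu)|/\beta(\hat y)$. Note that $\kappa\to0$ as $\nu\to\infty$.

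Let $\mathcal O$ be the set of $(\tau,y)\in(-\tau_0,\tau_0)\times B'$ for which $(\varphi_\tau g_\nu,y,n)$ is a return with both ends in $B$ and index $j$. This set is open by Lemma 2(b). Writing $D(\tau,y)$ for the gap, define on $\mathcal O$
$$\Phi(\tau,y)=\frac{|D(\tau,y)|}{\beta(y)}+\sqrt\kappa\,|\tau|.$$

*Existence of a minimum.* The set $\{\Phi\le\kappa\}$ contains $(0,\hat y)$. We check that it is compact. Any limit point satisfies
$$|\tau|\le\sqrt\kappa,\qquad y\in\overline{B'},\qquad|D|\le\kappa\beta(y).$$
For small $\kappa$, both ends of the limiting return lie in $B$. Its index is $j$ by Lemma 2(b). By (H) its gap is nonzero, so $\beta(y)>0$. The limit thus belongs to $\mathcal O$.

Let $(\tau,y)$ minimize $\Phi$. Let $R=(g,y,n)$ be the corresponding return and $D$ its gap.

*Direction of the gap.* Apply Lemma 2(c). Since $|\bar y-y|\le30d\kappa\beta(y)$, we have $\beta(\bar y)\ge\frac34\beta(y)$ for small $\kappa$. Thus $(\tau,\bar y)\in\mathcal O$, and minimality gives
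$$\tfrac34|D|\le|D(\bar R)|\le|D^j|+O(\eta)|D|.$$
Hence $|D^j|\ge|D|/2$. Define $\xi_n=\langle D/|D|,\cdot\rangle$ and $\xi_i=\xi_nDg^{n-i}(y_i)$.

*Variation of $y$.* The equation $\partial_y\Phi=0$ reads
$$\xi_0-\xi_n=\frac{|D|\,d\beta_y}{\beta(y)}=\xi_nT,\qquad\text{where}\quad Tv=\frac{d\beta_y(v)}{\beta(y)}\,D.$$
Here $\|T\|\le\kappa\sup|d\beta|$. Taking $J=(I+T)^{-1}$ proves (i).

The covector $\xi_0$ is fixed by the period map $J\,Dg^n(y)$. By (1), the eigenvalues of this map on different spaces $F_a(0)$ have different moduli, and those on $F_0(0)$ and $F_{k+1}(0)$ are off the unit circle. Therefore $\ker\xi_0=\bigoplus_{a\ne l}F_a(0)$ for a single $l\in\{1,\dots,k\}$.

If $l\ne j$, then $\xi_0(e_j)=O(\eta)$. This is impossible, because $\xi_0$ is close to $\xi_n$ and $|\xi_n(e_j)|\ge1/2$. So $l=j$, and invariance gives (ii).

*Variation of $\tau$.* By the chain rule,
$$\partial_\tau|D|=\sum_{i=1}^n\xi_i(Z(y_i)).$$
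At a minimum of $\Phi$, this has absolute value at most $\beta(y)\sqrt\kappa\le\sqrt\kappa$. All the required bounds follow by taking $\nu$ large. ∎

## 5. Proof of Theorem A

Consider the indices that occur along some sequence of returns whose maps tend to $f$ in $\mathcal D$ and whose ends both tend to $x$. There is at least one such index, since $x$ is nonwandering. Let $j$ be the largest, and fix a sequence $R_\nu$ realizing it.

By maximality, there are a ball $B_1\subset B\cap U_0$ about $x$ and a neighborhood $\mathcal U_1\subset\mathcal U$ of $f$ such that every return of a map in $\mathcal U_1$ with ends in $B_1$ has index at most $j$.

Take a smaller ball $B'$ about $x$. Take a smooth function $\chi\ge0$, supported in $B_1$ and equal to $1$ near $\overline{B'}$. Apply Lemma 4 with $Z=\chi e_j$. For small $\varepsilon$, we have $g\in\mathcal U_1$ and $\chi(y_n)=1$.

If $0<i<n$ and $y_i\in B_1$, Lemma 3 gives $\sigma_j(g,y,i)=+1$. Thus $Dg^i(y)$ sends a vector of $F_j(0)$ close to $e_j$ to a positive multiple of a vector close to $e_j$. By (ii), both $\ker\xi_0$ and $\ker\xi_i$ are $O(\eta)$-close to $e_j^\perp$. Since $\xi_0=\xi_iDg^i(y)$, the numbers $\xi_i(e_j)$ and $\xi_0(e_j)$ have the same sign.

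By (i), $\xi_n(e_j)$ also has this sign, and has absolute value at least $1/2$. Therefore
$$\Big|\sum_{i=1}^n\xi_i(Z(y_i))\Big|=\sum_{i:\,1\le i\le n,\ y_i\in B_1}\chi(y_i)\,|\xi_i(e_j)|\ge\frac12.$$
This contradicts (iii). So (H) is false, and Theorem A follows. ∎

## 6. Proof of Theorem B

Assume (H) in the conservative setting. We will either find a periodic point of $f$ itself or construct a divergence-free field to use in Lemma 4.

### Step 1: an invariant orientation on an open set

Let $K_l\subset B$ consist of the points that are the common limit of both ends of a sequence of $f$-returns of index $l$. These finitely many sets are closed in $B$. They cover $B$ by Poincaré recurrence.

Choose a point of $B$ outside all their boundaries, and let $j$ be the largest $l$ for which $K_l$ contains it. A small ball $B_1$ about this point satisfies $B_1\subset K_j$, and all $f$-returns with ends in $B_1$ have index at most $j$.

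We claim that every return $(f,y,i)$ with ends in $B_1$ has $\sigma_j=+1$. Choose returns $(f,z_\nu,n_\nu)$ of index $j$ whose ends tend to $y$. Since $y$ is not periodic, $n_\nu\to\infty$. For large $\nu$, time $i$ is an intermediate visit to $B_1$, so Lemma 3 gives $\sigma_j(f,z_\nu,i)=+1$. The claim follows by continuity.

Consequently, the orientation of $E_j|B_1$ given by $e_j$ extends to a continuous invariant orientation on the open invariant set
$$W=\bigcup_{n\in\mathbb Z}f^n(B_1).$$
Let $e$ be the positive unit vector field of $E_j$ on $W$. Let $\theta$ be the continuous one-form on $W$ with $\theta(e)=1$ and kernel $\bigoplus_{a\ne j}E_a$. Then $f^*\theta$ is a positive multiple of $\theta$.

### Step 2: a positive loop

Call a piecewise $C^1$ path in $W$ *positive* if $\theta$ is positive on all its one-sided velocities. Write $y\ll z$ if a positive path goes from $y$ to $z$. This relation is open, transitive and $f$-invariant. Segments in $B_1$ in the direction $e_j$ are positive.

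We claim that $y\ll y$ for some $y\in B_1$. Suppose not. As with Geroch's time functions [G], consider the volume of the future $I(y)=\{z:y\ll z\}$. Since $f$ preserves $m$,
$$m(I(fy))=m(I(y)). \tag{8}$$

Since $B_1\subset K_j$, Lemma 2(c) gives an $f$-return whose ends lie in $B_1$ and differ by a multiple of $e_j$. This multiple is nonzero by (H). Label the ends $w,w'$ so that $w'-w$ is a positive multiple of $e_j$. Then $I(w')\subset I(w)$.

Every $z$ near the midpoint of the segment satisfies $w\ll z\ll w'$. Such a point belongs to $I(w)$. It does not belong to $I(w')$, since otherwise $z\ll z$. Hence $m(I(w))>m(I(w'))$, contradicting (8).

So there is a positive loop $\gamma$ in $W$ that meets $B_1$.

### Step 3: a divergence-free field

We spread $\gamma$ into a vector field; compare [S] and [GS, §6]. Choose a smooth family of diffeomorphisms $\Psi_v$, for $v$ near $0$ in some $\mathbb R^N$, such that $\Psi_0=\mathrm{id}$ and $v\mapsto\Psi_v(z)$ is a submersion for every $z$. The time-one maps of linear combinations of vector fields spanning $TM$ form such a family.

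For small $v$, the loops $\gamma_v=\Psi_v\circ\gamma$ lie in a fixed compact subset of $W$ and satisfy $\theta(\dot\gamma_v)\ge c|\dot\gamma_v|$ for some $c>0$. Take a smooth bump function $\zeta\ge0$ supported on such $v$, with $\zeta(0)>0$. Define $Z$ by requiring
$$\int_M\omega(Z)\,dm=\int\zeta(v)\Big(\int_{\gamma_v}\omega\Big)dv$$
for every continuous one-form $\omega$.

For each $t$, integration along the fibers of the submersion $v\mapsto\gamma_v(t)$ gives a smooth vector field, with each derivative bounded uniformly in $t$. Integrating over $t$ shows that $Z$ exists and is smooth. Taking $\omega$ exact shows that $Z$ is divergence-free.

The support of $Z$ is a compact subset of $W$. Each value of $Z$ is an integral of vectors in the convex cone $\{\theta\ge c|\cdot|\}$, so
$$\theta(Z)\ge c|Z|. \tag{9}$$
Since $\gamma$ meets $B_1$, we have $\int_{B_1}\theta(Z)\,dm>0$. Choose a ball $B'$ with closure in $B_1$ such that $Z$ does not vanish on $\overline{B'}$.

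### Step 4: the contradiction

The center of $B'$ belongs to $K_j$. Apply Lemma 4 with $g_\nu=f$ and this field $Z$, and let $\varepsilon\to0$. The map $g=\varphi_\tau f$ preserves $W$, so all the points $y_i$ lie in $W$.

Since $\Lambda=M$, the $J$-closed cocycles are $\delta$-cocycles with $\delta\to0$. By Lemma 1 and Lemma 4(i)–(ii),
$$\xi_i=c_i\big(\theta_{y_i}+o(1)\big),\qquad c_i\ne0,$$
uniformly for $0\le i\le n$. Also, $|c_n|$ is bounded away from zero.

The flow $\varphi_\tau$ is the identity outside a compact subset of $W$. Hence $D\varphi_\tau e(w)=e(\varphi_\tau w)+o(1)$ uniformly on $W$. It follows that $Dg\,e(y_i)$ is a positive multiple of $e(y_{i+1})+o(1)$. The relation $\xi_i=\xi_{i+1}Dg(y_i)$ now shows that all the $c_i$ have the same sign.

By (9), for small $\varepsilon$,
$$\Big|\sum_{i=1}^n\xi_i(Z(y_i))\Big|\ge\frac c2\sum_{i=1}^n|c_i|\,|Z(y_i)|\ge\frac c2\,|c_n|\,|Z(y_n)|.$$
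The right side is bounded away from zero, contradicting Lemma 4(iii). This proves Theorem B. ∎

## 7. Proof of Theorem C

This section uses only Section 2. Now let $e_j$ denote the positive unit vector field of $E_j$, extended continuously near $\Lambda$. Let $\theta_j$ be the one-form with $\theta_j(e_j)=1$ that vanishes on the other $E_a$.

Choose smooth vector fields $X_l$ so close to $e_l$ on $\Lambda$ that each entry of the matrix $(\theta_j(X_l))$ differs from that of the identity by at most $1/(4k)$. If $k=0$, there are no fields to choose and the center steps below are omitted.

**Lemma 5.** *There are $\delta_1,K_1>0$ with the following property. Let $(L_i)$ be a $\delta_1$-cocycle over $(y_i)$, and let $n\ge1$. For $1\le i\le n$, let $Y_{l,i},h_i\in T_{y_i}M$ satisfy $|Y_{l,i}-X_l(y_i)|\le\delta_1$ and $|h_i|\le1$. Then the system*
$$w_i=L_{i-1}w_{i-1}+\sum_lt_lY_{l,i}+h_i\qquad(1\le i\le n) \tag{10}$$
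*has a solution with $|t|+|w_0|+|w_n|\le K_1$. If the cocycle is $n$-periodic, one can take $w_n=w_0$.*

*Proof.* Let $\theta_{j,i}$ be the covector that vanishes on $F_a(i)$ for $a\ne j$ and equals $1$ on $e_j(y_i)$. For small $\delta_1$, it is as close as we wish to $\theta_j$.

Because the orientations are invariant, $\theta_{j,i}L_{i-1}$ is a positive multiple of $\theta_{j,i-1}$. We can therefore choose $c_{j,i}>0$ such that the covectors $\xi_{j,i}=c_{j,i}\theta_{j,i}$ satisfy
$$\xi_{j,i}L_{i-1}=\xi_{j,i-1},\qquad\sum_{i=1}^nc_{j,i}=1.$$

Put $\Gamma_{jl}=\sum_{i=1}^n\xi_{j,i}(Y_{l,i})$. This is a convex combination of the numbers $\theta_{j,i}(Y_{l,i})$. So for small $\delta_1$, each entry of $\Gamma-I$ is at most $1/(2k)$ in absolute value, and $\|\Gamma^{-1}\|\le2$. Define $t$ by
$$(\Gamma t)_j=-\sum_{i=1}^n\xi_{j,i}(h_i).$$
Then $t$ and the vectors $b_i=\sum_lt_lY_{l,i}+h_i$ are uniformly bounded. So are the components $b_i^a\in F_a(i)$. We solve (10) in each component.

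In a center component $j$, start with $w_0^j=0$. Then $\xi_{j,n}(w_n^j)=\sum_i\xi_{j,i}(b_i)=0$, so $w_n^j=0$.

For the two remaining components, extend $(b_i)$ to $\mathbb Z$, periodically in the periodic case and by zero otherwise. Set
$$w_i^0=\sum_{\ell\le i}L_{i-1}\cdots L_\ell\,b_\ell^0,\qquad w_i^{k+1}=-\sum_{\ell>i}(L_{\ell-1}\cdots L_i)^{-1}b_\ell^{k+1}.$$
By Lemma 1, these series are bounded by a fixed geometric series. They solve the corresponding components of (10), and are periodic in the periodic case. ∎

*Proof of Theorem C.* Put $K=2K_1$. On $\mathbb R^k\times M^{n+1}$, minimize the proper continuous function
$$\Phi=K\max_{1\le i\le n}\operatorname{dist}(f_\tau y_{i-1},y_i)+|\tau|+\operatorname{dist}(y_0,x_0)+\operatorname{dist}(y_n,x_n).$$
If $x_n=x_0$, impose the constraint $y_n=y_0$. The given pseudo-orbit, with $\tau=0$, shows that the minimum is at most $K\delta$. It remains to show that all jumps vanish at a minimizer.

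Suppose they do not. Let $P_i$ be parallel transport along the short geodesic from $f_\tau y_{i-1}$ to $y_i$, and put
$$L_{i-1}=P_i\,Df_\tau(y_{i-1}),\qquad Y_{l,i}=P_i\,\partial_{\tau_l}f_\tau(y_{i-1}).$$
If $x_n=x_0$, extend this cocycle periodically. Otherwise, attach $Df$ along the backward orbit of $x_0$ and the forward orbit of $x_n$, using parallel transport at the two junctions. By localization and the bound $\Phi\le K\delta$, Lemma 5 applies once $\delta_0$ is small, independently of $n$.

If the $i$th jump is nonzero, let $h_i$ be the unit vector at $y_i$ pointing toward $f_\tau y_{i-1}$. Otherwise let $h_i=0$. Take the solution of (10) given by Lemma 5, and move $\tau$ with velocity $t$ and each $y_i$ with velocity $w_i$. In the periodic case $w_n=w_0$, so we can keep $y_n=y_0$.

By the first variation formula, every nonzero jump has derivative
$$-\Big\langle h_i,\ w_i-L_{i-1}w_{i-1}-\sum_lt_lY_{l,i}\Big\rangle=-1.$$
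The zero jumps do not affect the maximum for a short time. So the right derivative of $\Phi$ is at most
$$-K+|t|+|w_0|+|w_n|\le-K_1<0.$$
This contradicts minimality. Hence all jumps vanish, and $y=y_0$ is the required point. ∎

## 8. Proof of Corollary D

Crovisier, Sambarino and Yang [CSY, §1.1, Main Theorem] consider the diffeomorphisms that admit a filtration in which the maximal invariant set of each level has simple center. These form a $C^1$-open set. They prove that every diffeomorphism is a $C^1$-limit either of such diffeomorphisms or of diffeomorphisms with a homoclinic tangency.

Let $\mathcal P$ be the part of this open set outside $\overline{HT}$. Each chain class lies in the maximal invariant set of one level. Theorem A therefore gives the first assertion of (1).

The generic assertions follow by the usual Baire argument. Each of the three classes of diffeomorphisms is open in the appropriate space. For $V$ in a countable basis of $M$, let $\mathcal O_V$ be the interior of the set of maps with a periodic point in $V$.

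A periodic point can be made persistent by a small perturbation that removes the eigenvalue $1$. This is also possible conservatively when $d\ge2$. So if $V$ contains a closable point of $f$, then $f\in\overline{\mathcal O_V}$. A generic $f$ lies on the boundary of no $\mathcal O_V$, and hence has a periodic point in every such $V$. Theorems A, B and C now give the three density statements.

Finally, for basis sets $V,V'$, consider the open set
$$\{g:\ g^n(V)\cap V'\ne\emptyset\text{ for some }n\ge1\}.$$
By Theorem C, a chain transitive $f$ in the class of (3) lies in the closure of each of these sets. If $f$ is generic, it lies in each of them, and is therefore transitive. ∎
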